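# Closed anti-de Sitter manifolds: exotic in dimension five, standard above

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeghib conjectured that every compact quotient of anti-de Sitter space of dimension 2n+1 ≥ 5 comes from a lattice in U(n,1). We disprove this in dimension 5 and prove it in every higher dimension. We also show that the pseudo-Riemannian hyperbolic spaces of signatures (4,2) and (8,6) have no compact quotients.

## Introduction

Let $\mathbf H^{p,q}=\{x\in\mathbb R^{p,q+1}:\langle x,x\rangle=-1\}$ and $\mathrm{AdS}^{p+1}=\mathbf H^{p,1}$. A *compact quotient* is a quotient by a discrete subgroup $\Gamma\subset O(p,q+1)$ acting properly and cocompactly.

**Previous results.** Closed anti-de Sitter manifolds are complete [Kl] and odd-dimensional. Kulkarni [Ku] observed that uniform lattices of $U(n,1)$ give compact quotients of $\mathrm{AdS}^{2n+1}$. Call $\Gamma$ *standard* if a finite-index subgroup is conjugate into $U(n,1)$. Non-standard quotients exist in dimension 3 [Go].

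Zeghib's conjecture ([Ze]; [B+, Question 2.1]) says that all compact quotients are standard when $n\ge2$. Three things were known:

- A non-standard $\Gamma$ is Zariski dense [Ze].
- Standard quotients cannot be deformed into non-standard ones (Raghunathan and Weil; see [B+, §2.2]).
- $\Gamma$ is always an Anosov subgroup (Kassel–Tholozan [KT]).

Kobayashi's space form conjecture says that, for $p,q\geq1$, compact quotients of $\mathbf H^{p,q}$ exist only for $(p,q)=(2n,1),(4n,3),(8,7)$. Kassel–Morita–Tholozan [KMT] proved that $p$ must satisfy a Hurwitz–Radon divisibility condition. They ask about the first remaining case, $\mathbf H^{4,2}$ [KMT, Question 1.15]. For that space, Li [Li] excluded groups that lie in split $G_2$ or are also Anosov for isotropic lines.

**New results.**

**Theorem A.** *There are a smooth aspherical complex projective surface $S$ and a faithful, Zariski-dense representation $\rho:\pi_1S\to SO_0(4,2)$ acting freely, properly and cocompactly on $\mathrm{AdS}^5$. The quotient is a circle bundle over $S$. No finite-index subgroup of $\pi_1S$ is isomorphic to a uniform lattice of $U(2,1)$.*

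**Theorem B.** *For $n\ge3$, every compact quotient of $\mathrm{AdS}^{2n+1}$ is standard.*

**Theorem C.** *For odd $k\ge3$, the space $\mathbf H^{k+1,k-1}$ has no compact quotient.*

Theorems A and B decide Zeghib's conjecture in every dimension. The new cases of Theorem C are $\mathbf H^{4,2}$ and $\mathbf H^{8,6}$. With [KMT], this proves the space form conjecture for $p\le7$; we do not settle it in general. It also disproves [KMT, Conjecture 1.14], going back to Kobayashi–Yoshino, which predicts compact quotients of both spaces.

**Method.** We start from the idea of Guéritaud–Guichard–Kassel–Wienhard [GGKW]: linear drift of the Cartan projection away from a wall governs properness and also produces a transverse boundary map. For Theorem A we obtain such drift from a Higgs bundle. For Theorems B and C we combine the boundary map with volume estimates.

Section 2 also draws on Hirzebruch's covers branched over line arrangements, Simpson's approach to uniformization [S1], the use of Higgs bundles for $\mathrm{AdS}^3$ in [AL], and a gradient argument of the kind used in [Fi]. The closed forms in §3.4 come from Rumin's complex [Ru].

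## 1. Cartan projection and boundary map

For $p>k\ge2$, write $x=(a,u,b)\in\mathbb R^k\times\mathbb R^{p-k}\times\mathbb R^k$, with
$$\langle x,x\rangle=|u|^2-2a\cdot b .$$
Bars denote Euclidean norms. Let $K\subset O(p,k)$ be the subgroup preserving $|x|$. Every $g\in O(p,k)$ can be written $k_g\,e^{\mu(g)}k'_g$ with $k_g,k'_g\in K$. Here $e^\mu$ multiplies $a_i$ by $e^{\mu_i}$ and $b_i$ by $e^{-\mu_i}$, and $\mu_1\ge\dots\ge\mu_k\ge0$. Put
$$\sigma=\mu_1+\dots+\mu_k,\qquad \Xi(g)=k_g\{u=b=0\}.$$
If $\mu_k(g)>0$, then $\Xi(g^{-1})=k_g'^{-1}\{a=u=0\}$.

Suppose $\Gamma$ gives a compact quotient of $\mathbf H^{p,k-1}$. We use the following facts.

**(F1)** [KT] The group $\Gamma$ is non-elementary word hyperbolic and Anosov, with $\mu_k(\gamma)\ge c|\gamma|-C$ for some $c,C>0$.

**(F2)** [GGKW, Theorems 1.3 and 5.3] The map $\Xi$ extends continuously to $\Gamma\cup\partial\Gamma$. Its boundary values $V_\xi$ are isotropic $k$-planes, equivariant in $\xi$. They are *transverse*: $V_\xi\cap V_{\xi'}^\perp=0$ for $\xi\ne\xi'$.

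**(F3)** Let $\gamma_j\to\xi$, and let $P_j$ range in a compact set of negative definite $k$-planes. Then $\gamma_jP_j\to V_\xi$, and $\gamma_j$ multiplies Euclidean volume on $P_j$ by $\asymp e^{\sigma(\gamma_j)}$.

Fact (F3) follows from the first two, because the planes $k'_{\gamma_j}P_j$ are uniformly transverse to $\{a=0\}$.

## 2. Proof of Theorem A

### 2.1 The surface

Let $F=\{\tau_0^3+\tau_1^3+\tau_2^3+\tau_3^3=0\}\subset\mathbb{CP}^3$ be the Fermat cubic, and put $f_j=\tau_0^3+\tau_j^3$. The divisor $\mathcal L=\{f_1f_2f_3=0\}$ is the union of the 27 lines.

It has 18 triple points, where two coordinates vanish, and 81 nodes, where two of the $f_j$ vanish. Each line contains 2 triple points and 6 nodes.

**Lemma 1.** *There is a finite Galois cover $\pi:S\to F$, with $S$ smooth and projective, that has ramification index 2 along each line and is unramified off $\mathcal L$.*

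*Proof.* Near each point, $(F,\mathcal L)$ is the quotient of a ball in $\mathbb C^2$ by a reflection group, with ramification index 2 along $\mathcal L$. This local group is $\mathbb Z/2$ at a smooth point of $\mathcal L$ and $(\mathbb Z/2)^2$ at a node.

At a triple point it is the group of order 16 generated by $\mathrm{diag}(1,-1)$, the coordinate swap and $iI$. The quotient map is $(s,t)\mapsto((s^2+t^2)^2,(s^2-t^2)^2)$. The Hopf loop around the triple point represents $iI$. This 2-group has cyclic centre, so every nontrivial normal subgroup contains $-I$.

It suffices to find a linear representation of $\pi_1(F\setminus\mathcal L)$ that kills the squares of meridians and is injective on all local groups. Indeed, Selberg's lemma then gives a finite quotient with the same properties. The corresponding normal branched cover is locally a ball, hence smooth.

The sign characters of $\sqrt{f_1/f_2}$ and $\sqrt{f_1/f_3}$ handle smooth points and nodes. At triple points we need a representation in which the Hopf loop has nontrivial square. We use a Lauricella connection (cf. [CHL]). Let
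$$(t_0,t_1,t_2,t_3)=(\tfrac14,\tfrac1{12},\tfrac14,\tfrac5{12}),\qquad R_{ij}v=(v_i-v_j)(t_je_i-t_ie_j),$$
acting on $W=\{v\in\mathbb C^4:\sum t_iv_i=0\}$.

For a set $I$ of indices, let $R_I$ be the sum of the $R_{ij}$ with $i<j$ in $I$. It equals $\sum_{i\in I}t_i$ times the projection onto the vectors of $W$ supported in $I$. This projection is orthogonal for the form $\sum t_i|v_i|^2$. Hence $R_I$ and $R_J$ commute when $I,J$ are nested or disjoint. These are the flatness conditions for
$$d-\sum_{i<j}R_{ij}\,d\log(z_i-z_j).$$

Since $R_{\{0,1,2,3\}}=\mathrm{Id}$, the monodromy descends to the complement of the six lines $z_i=z_j$ in $\mathbb P(\mathbb C^4/\mathbb C(1,1,1,1))$. The residues are non-resonant, so the meridian of $z_i=z_j$ acts by a conjugate of $\exp(2\pi iR_{ij})$. It has order 3 for $ij=01,12,23,03$ and order 2 for $ij=02,13$. The Hopf loop at $z_0=z_1=z_2$ has the eigenvalue $e^{2\pi i\cdot7/12}$.

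Map $F$ to this plane by $z_i-z_{i+1}=\tau_i^3$, with indices mod 4. The map is ramified to order 3 over the four lines with meridians of order 3. The other two lines pull back into $\mathcal L$. We therefore get a representation of $\pi_1(F\setminus\mathcal L)$ killing the squares of meridians.

A Hopf loop at $\tau_0=\tau_1=0$ maps to the cube of the Hopf loop above. It has the eigenvalue $-i$, so its square is nontrivial. Now take the direct sum over all permutations of the coordinates, together with the two characters. ∎

Let $N=\deg\pi$, and let $R$ be the reduced ramification divisor, so that $\mathcal O(2R)=\pi^*\mathcal O(9)$. Put $\eta=\mathcal O(R)\otimes\pi^*\mathcal O(-4)$. Then
$$\pi^*\mathcal O(1)=\eta^2,\qquad \mathcal O(R)=\eta^9,\qquad K_S=\eta^7 .$$
So $\eta$ is ample, with self-intersection $h=3N/4$.

The smooth part of $\mathcal L$ has Euler characteristic $27(2-8)=-162$. Thus $\chi(F\setminus\mathcal L)=9+162-99=72$, and
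$$c_2(S)=N\left(72-\tfrac{162}2+\tfrac{81}4+\tfrac{18}{16}\right)=\tfrac{99}8N=\tfrac{33}2h,\qquad c_1^2(S)=49h. \tag{1}$$

### 2.2 A Higgs bundle

The projective second fundamental form of $F$ is a section of $\mathrm{Sym}^2\Omega_F^1\otimes\mathcal O(3)$. It is nondegenerate off the Hessian curve $\tau_0\tau_1\tau_2\tau_3=0$, and it vanishes on the tangent direction of each line.

In local coordinates where a line is $\{x=0\}$, it therefore reads $\alpha\,dx^2+\beta\,dx\,dt+x\gamma\,dt^2$. Its pullback under $x=s^2$ is divisible by $s$. Dividing by the equation of $R$, and extending over finitely many points by Hartogs' theorem, gives a generically nondegenerate form
$$B\in H^0(S,\mathrm{Sym}^2\Omega^1_S\otimes\eta^{-3}).$$

Define
$$E=E_0\oplus E_1\oplus E_2=\mathcal O\oplus T_S\oplus\eta^{-3},\qquad \theta_v(f,w,m)=(0,\,fv,\,B(v,w)).$$
The symmetry of $B$ gives $\theta\wedge\theta=0$. We have $\det E=\eta^{-10}$, and (1) gives the key identity
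$$\mathrm{ch}_2(E)=\tfrac12(49-33+9)h=\tfrac{25}2h=\tfrac18c_1(E)^2. \tag{2}$$

*The Higgs bundle $(E,\theta)$ is stable with respect to $\eta$.* In units of $h$, the slopes of $E$, $E_1$, $E_2$ are $-5/2$, $-7/2$, $-3$. Since $K_S$ is ample, $T_S$ is semistable by the Aubin–Yau theorem. So every subsheaf of $E_1\oplus E_2$ has slope at most $-3$. A $\theta$-invariant subsheaf with nonzero projection to $E_0$ generically contains $E_2$ and then $E_1$, so it has rank 4. This proves stability, and the same proof works on every finite étale cover of $S$.

We now apply Simpson's theorem [S1, Theorem 1, Proposition 3.4 and §8]. It says that a stable system of Hodge bundles of rank $r$ with $2r\,\mathrm{ch}_2=c_1^2$ has a Hermitian metric for which the $E_i$ are orthogonal and
$$D=\nabla+\theta+\theta^*$$
is projectively flat. Here $\nabla$ is the Chern connection. The connection $D$ preserves the Hermitian form $H$ obtained by changing the sign of the metric on $E_0$ and $E_2$.

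Choose local unitary frames $e_0$ of $E_0$, $e_1,e_2$ of $E_1$, and $e_3$ of $E_2$. Then
$$\theta e_0=\sum\varphi_je_j,\quad \theta e_j=\psi_je_3,\quad \theta^*e_j=\bar\varphi_je_0,\quad\theta^*e_3=\sum\bar\psi_je_j. \tag{3}$$
Here $\varphi_1,\varphi_2$ is a $(1,0)$-coframe and $\psi_j=\sum_l B_{jl}\varphi_l$, with $(B_{jl})$ symmetric.

**Lemma 2.** *The function $u=|\det(B_{jl})|$ is everywhere less than 1.*

*Proof.* Put $\Phi=\sum\varphi_j\wedge\bar\varphi_j$ and $\Psi=\sum\psi_j\wedge\bar\psi_j$, and write $D^2=\omega\,\mathrm{Id}$. The diagonal blocks of this equation show that $E_0$, $\det E_1$ and $E_2$ have curvatures
$$\omega+\Phi,\qquad 2\omega+\Psi-\Phi,\qquad \omega-\Psi .$$
The function $u$ is the norm of the holomorphic section $\det B$ of $(E_0\otimes E_2)^2\otimes(\det E_1)^{-2}=\eta^8$. This bundle has curvature $4(\Phi-\Psi)$. Hence $\partial\bar\partial\log u=2(\Psi-\Phi)$ where $u>0$.

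Let $L$ be the trace of $\partial\bar\partial$ in the coframe $\varphi$. Then
$$L\log u=2\Big(\sum|B_{jl}|^2-2\Big)\ge4(u-1)\ge4\log u .$$
At a maximum of $u$, the first inequality gives $u\le1$. If $u=1$ somewhere, the strong maximum principle for $L-4$ gives $u\equiv1$. This is impossible, since a section of the ample bundle $\eta^8$ has zeros. ∎

### 2.3 The action on AdS⁵

Give $\eta$ the metric induced by $\det E=\eta^{-10}$. Then $\Lambda^2E\otimes\eta^5$ is flat. It carries a parallel Hermitian form $H$ and a parallel symmetric form given by the wedge product.

Comparing these two forms gives a parallel real structure. Write $e_{ij}=e_i\wedge e_j$, using a unit frame of $\eta^5$ for which $e_{01}\wedge e_{23}=1$. The real structure exchanges
$$e_{03}\leftrightarrow e_{12},\qquad e_{01}\leftrightarrow-e_{23},\qquad e_{02}\leftrightarrow e_{13}.$$
On the real points, $-H$ has signature $(4,2)$, and $P=\{\lambda e_{03}+\bar\lambda e_{12}:\lambda\in\mathbb C\}$ is a negative definite plane subbundle.

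We obtain a representation $\rho:\Gamma=\pi_1S\to SO_0(4,2)$ and an equivariant family of negative planes $P_s\subset\mathbb R^{4,2}$, for $s\in\widetilde S$. Let $A_v:P_s\to P_s^\perp$ be the derivative of this family in the direction $v\in T_s\widetilde S$.

**Lemma 3.** *For each nonzero $y\in P_s$, the map $v\mapsto A_vy$ is an isomorphism $T_s\widetilde S\to P_s^\perp$.*

*Proof.* Let $y=\lambda e_{03}+\bar\lambda e_{12}$. By (3), the $e_{01}$ and $e_{02}$ components of $Ay$ are $\lambda\bar\psi_1-\bar\lambda\bar\varphi_2$ and $\lambda\bar\psi_2+\bar\lambda\bar\varphi_1$. Put $t=\lambda/\bar\lambda$. Both components vanish on $v$ exactly when
$$\begin{pmatrix}B_{11}&B_{12}-t\\B_{12}+t&B_{22}\end{pmatrix}\begin{pmatrix}\varphi_1(v)\\\varphi_2(v)\end{pmatrix}=0 .$$
The determinant is $\det B+t^2$, which is nonzero by Lemma 2. Both spaces have real dimension 4. ∎

Let $\widehat M=\{(s,x):x\in P_s,\ \langle x,x\rangle=-1\}$, a circle bundle over $\widetilde S$. By Lemma 3, the equivariant map $\widehat M\to\mathrm{AdS}^5$, $(s,x)\mapsto x$, is a local diffeomorphism. We show that it is bijective.

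Lift a Riemannian metric from $S$. By compactness there is $c>0$ with $\|A_vy\|\ge c\|v\|\|y\|$, using the definite norms on $P_s$ and $P_s^\perp$.

Fix $x\in\mathrm{AdS}^5$. Split it as $x^-+x^+\in P_s\oplus P_s^\perp$, and put $f(s)=\|x^+\|^2$. Then $\|x^-\|^2=1+f$ and $df(v)=-2\langle A_vx^-,x^+\rangle$. Hence $r_x=\operatorname{arsinh}\sqrt f$ satisfies
$$\|dr_x\|\ge c\quad\text{wherever } f>0. \tag{4}$$

By Lemma 3, the zeros of $f$ are nondegenerate minima. By (4), the downward gradient line of $f$ from $s$ has length at most $r_x(s)/c$, so it converges to a zero. The basins of the zeros are open and partition the connected space $\widetilde S$. So there is exactly one zero, which means that $x$ lies in exactly one $P_s$.

Thus $\widehat M\cong\mathrm{AdS}^5$ equivariantly. It follows that $\rho$ is faithful and acts freely, properly and cocompactly, with quotient a circle bundle over $S$. The inclusion of a fibre in $\mathrm{AdS}^5$ is a homotopy equivalence, so $\widetilde S$ is contractible.

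Inequality (4) is the linear drift of [GGKW]. If $K$ is the stabilizer of $P_o$, it gives
$$\mu_2(\rho(\gamma))=\min_{x\in P_o\cap\mathrm{AdS}^5}r_x(\gamma o)\ge c\,\mathrm{dist}(o,\gamma o).$$

### 2.4 The quotient is exotic

By (1), the ratio of signature to Euler characteristic of $S$ is $32/99$. For a compact quotient of the complex 2-ball it is $1/3$. Both manifolds are aspherical, and the absolute value of this ratio is invariant under finite covers and homotopy equivalence. So no finite-index subgroup of $\Gamma$ is isomorphic to a uniform lattice of $U(2,1)$.

For Zariski density we use [S2, Lemma 1.2 and Theorem 1]. Flat tensor bundles built from $E$ and $\eta$ have semisimple monodromy, and their parallel sections are the holomorphic sections killed by $\theta$.

Pass to a finite cover on which the Zariski closure is connected. Let $\mathfrak l\subset\mathfrak{so}_6(\mathbb C)=\mathfrak{sl}_4(\mathbb C)$ be its complexified Lie algebra. By stability, $\mathrm{End}\,E$ has only scalar parallel sections, so $\mathfrak l$ is irreducible on $\mathbb C^4$.

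A proper irreducible subalgebra of $\mathfrak{sl}_4$ lies in $\mathfrak{sp}_4$ or $\mathfrak{so}_4$. It would give an isomorphism of Higgs bundles $E\cong E^*\otimes\eta^{-5}$. Comparing the kernels of $\theta$ would give $\eta^{-3}\cong\eta^{-5}$, contradicting ampleness. This proves Theorem A. ∎

## 3. Proof of Theorem B

Let $\Gamma$ give a compact quotient of $\mathrm{AdS}^{2n+1}$, and put $m=2n-2\ge4$. We may assume that $\Gamma$ is torsion-free and lies in $SO_0(2n,2)$. Put $d=\mu_1-\mu_2$.

Suppose that $\Gamma$ is not standard. By Zeghib's theorem ([Ze]; see [B+, §2.2]) it is Zariski dense. Its limit cone then has nonempty interior [Be], so **$d$ is unbounded on $\Gamma$**. We derive a contradiction from this.

Fix a compact set $\mathcal C$ with $\Gamma\mathcal C=\mathrm{AdS}^{2n+1}$, and a smooth $\Gamma$-invariant unit timelike vector field $U$. Put $P_x=\mathrm{span}(x,U(x))$.

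By (F3), if $x\to\infty$, every limit of $P_x$ is one of the planes $V_\xi$. So every nonzero null vector $v$ lies in some $V_\xi$. By (F2), this $\xi=\xi(v)$ is unique and depends continuously on $v$.

### 3.1 A convergent series

**Lemma 4.** $\sum_{\gamma\in\Gamma}e^{-n\sigma(\gamma)}<\infty$.

*Proof.* Define shadows using the Gromov product: $O_R(\gamma)=\{\xi\in\partial\Gamma:(e|\xi)_\gamma\le R\}$.

*(a) If $\xi\in O_R(\gamma)$, then $\gamma$ restricted to $\gamma^{-1}V_\xi$ has singular values $\asymp e^{\mu_1(\gamma)}$ and $\asymp e^{\mu_2(\gamma)}$.*

Indeed, $(\gamma^{-1}|\gamma^{-1}\xi)_e\le R$. By (F2) and compactness, the planes $\Xi(\gamma^{-1})$ and $\gamma^{-1}V_\xi$ are therefore uniformly transverse for all but finitely many $\gamma$.

*(b) Let $\lambda$ be the image under $v\mapsto\xi(v)$ of the $K$-invariant probability measure on unit null vectors. For large $R$,*
$$\lambda(O_R(\gamma))\gtrsim e^{-\mu_1(\gamma)-(m+1)\mu_2(\gamma)}=e^{-n\sigma(\gamma)}e^{md(\gamma)/2}.$$

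Let $W_\gamma$ be the set of unit null vectors $v$ such that $k'_\gamma v$ has $|a|\ge\frac12$ and $|a_1|\le e^{-d(\gamma)}$. Rotating $a$ and $b$ simultaneously shows that $W_\gamma$ has measure $\gtrsim e^{-d(\gamma)}$. The conformal map $v\mapsto\gamma v/|\gamma v|$ has Jacobian $|\gamma v|^{-(m+2)}$, and $|\gamma v|\lesssim e^{\mu_2(\gamma)}$ on $W_\gamma$. So the image of $W_\gamma$ has at least the claimed measure.

It remains to see that $\xi(\gamma W_\gamma)\subset O_R(\gamma)$ for a uniform $R$. Otherwise there are $v_j\in W_{\gamma_j}$ such that $\gamma_j^{-1}$ and $\xi(v_j)$ tend to the same boundary point. By (F2), the distance from $v_j$ to $\Xi(\gamma_j^{-1})$ then tends to 0. This contradicts $|a|\ge\frac12$.

*(c) Conclusion.* Suppose the series diverges. Then the critical exponent $\delta$ of $\sum e^{-s\sigma(\gamma)}$ is at least $n$, and it is finite by (F1).

Patterson–Sullivan theory for Anosov groups [Sa, CZZ] gives a non-atomic probability measure $\nu$ of full support on $\partial\Gamma$ with two properties. The Jacobian of $\gamma$ at $\xi$ is $|\det(\gamma|V_\xi)|^{-\delta}$, and $\Gamma$ acts ergodically for $\nu\otimes\nu$. By (a), $\nu(O_{R'}(\gamma))\lesssim e^{-n\sigma(\gamma)}$ for each fixed $R'$.

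Fix a large $R$. Among the shadows $O_R(\gamma)$ with $d(\gamma)\ge T$, choose a disjoint family greedily, in order of increasing word length. The corresponding shadows $O_{R'}$ cover all of them, for some $R'$ independent of $T$. Hence (b) gives
$$\nu\Big(\bigcup_{d(\gamma)\ge T}O_R(\gamma)\Big)\lesssim e^{-mT/2}.$$
So $d$ is bounded along geodesic rays to $\nu$-almost every point.

By ergodicity there is therefore a bi-infinite geodesic $(\gamma_j)$ along which $d$ is bounded and whose pair of endpoints $(\xi^-,\xi^+)$ has a dense orbit. By (a), $d(\gamma_i^{-1}\gamma_j)$ is within a constant of the logarithm of the condition number of
$$\gamma_i^{-1}\gamma_j:\ \gamma_j^{-1}V_{\xi^+}\to\gamma_i^{-1}V_{\xi^+}.$$
Condition numbers are submultiplicative and invariant under inversion. Passing through $\gamma_0$, we see that $d(\gamma_i^{-1}\gamma_j)$ is bounded over all $i,j$.

Since the orbit of $(\xi^-,\xi^+)$ is dense, every element of $\Gamma$ is some $\gamma_i^{-1}\gamma_j$ up to left and right factors of bounded length. So $d$ is bounded on $\Gamma$, a contradiction. ∎

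### 3.2 The limit set as a graph

Conjugate by $K$ so that $V_\infty=\{a=u=0\}$ is one of the planes $V_\xi$. The isotropic planes transverse to it are parametrized by $(z,y,w)\in\mathbb R^m\times\mathbb R^m\times\mathbb R$. They are the spans of
$$v_1=(1,0,z,\tfrac12|z|^2,w),\qquad v_2=(0,1,y,\,z\cdot y-w,\,\tfrac12|y|^2).$$
Each vector $v_1$ lies in exactly one $V_\xi$. So the planes $V_\xi\neq V_\infty$ form the graph $\Lambda$ of a continuous function $y(z,w)$ on $\mathbb R^{m+1}$. Put
$$\vartheta=dw-y\cdot dz,\qquad Z_i=\partial_{z_i}+y_i\partial_w,\qquad Y_i=\partial_{y_i}.$$

**Lemma 5.** *There are a smooth function $\psi$ and a point $p_0\in\Lambda$ such that $\psi|_\Lambda$ has a strict local maximum at $p_0$, and the vectors $Z\psi(p_0),Y\psi(p_0)\in\mathbb R^m$ are linearly independent.*

*Proof.* An *exterior normal* of a closed set is a nonzero covector $d\psi(p)$, where $\psi$ is $C^2$ and its restriction to the set has a local maximum at $p$. Exterior normals of $\Lambda$ exist, as one sees by taking nearest points. Each is realized by a quadratic polynomial with a strict local maximum.

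We use the Bony–Sjöstrand theorem [Hö, Theorem 8.5.9]. It says that if a smooth real function on the cotangent bundle vanishes on all exterior normals, then its Hamiltonian trajectory through an exterior normal consists of exterior normals for a short time.

Let $\zeta_i,\upsilon_i,\omega$ be the symbols of $Z_i,Y_i,\partial_w$. Suppose that $\zeta$ and $\upsilon$ are linearly dependent on every exterior normal.

If $\upsilon$ vanishes on all of them, the flow of $\upsilon_1$ gives a segment in $\Lambda$ with $z,w$ constant. This is impossible, since $\Lambda$ is a graph.

So some exterior normal has $\upsilon\ne0$ and $\zeta=-c\upsilon$. Choose a skew matrix $J$ with $J\upsilon\ne0$. The function $\zeta\cdot J\upsilon$ vanishes on all exterior normals. Its Hamilton equations are
$$\dot z=J\upsilon,\quad\dot y=-J\zeta,\quad\dot w=y\cdot\dot z,\quad\dot\zeta=-\omega J\zeta,\quad\dot\upsilon=-\omega J\upsilon,\quad\dot\omega=0 .$$
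They preserve the relation $\zeta=-c\upsilon$. We get a nonconstant curve in $\Lambda$ with $\dot y=c\dot z$ and $\dot w=y\cdot\dot z$. Differentiation shows that $v_2-cv_1$ is constant along it. This contradicts transversality. ∎

Normalize $\psi(p_0)=0$. Rotate $\mathbb R^m$ so that $Z\psi(p_0)$ and $Y\psi(p_0)$ span the first two coordinate directions.

### 3.3 Smooth approximations

For $\varepsilon>0$ put
$$v_1^\varepsilon=(1,0,z,\tfrac12(|z|^2+\varepsilon^2),w),\qquad x=v_1^\varepsilon/\varepsilon\in\mathrm{AdS}^{2n+1}.$$
The plane $P_x$ contains a unique vector of the form $v_2^\varepsilon=(0,1,y^\varepsilon,*,*)$. This defines a smooth function $y^\varepsilon(z,w)$.

As $\varepsilon\to0$, any limit of $P_x$ is a plane $V_\xi$ containing $v_1$. Hence $v_2^\varepsilon\to v_2$ and $y^\varepsilon\to y$ locally uniformly. Put
$$D_i=\partial_{z_i}+y_i^\varepsilon\partial_w,\qquad A_{ij}=D_iy^\varepsilon_j .$$

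**Lemma 6.** *There are scalar functions $c=c^\varepsilon(z,w)$ such that, on any compact set of points $(z,w)$, we have $\int|A-cI|^2\,dz\,dw\to0$ along some sequence $\varepsilon\to0$.*

*Proof.* Write $v_2^\varepsilon=cv_1^\varepsilon+sU(x)$, and put $\kappa=1/(\varepsilon|s|)$. Then $x\wedge U=\pm\kappa\,v_1^\varepsilon\wedge v_2^\varepsilon$. On the given compact set and for small $\varepsilon$, (F3) gives
$$\kappa\asymp e^{\sigma(\gamma)}\quad\text{when }x\in\gamma\mathcal C .$$

The vectors $t_i=D_iv_1^\varepsilon=(0,0,e_i,z_i,y_i^\varepsilon)$ are orthonormal and lie in $P_x^\perp$. Therefore
$$A_{ij}=\langle D_iv_2^\varepsilon,t_j\rangle=c\,\delta_{ij}+\frac s\varepsilon\,\langle dU(t_i),t_j\rangle .$$
The last inner product is bounded, by cocompactness. So $|A-cI|\lesssim\varepsilon^{-2}\kappa^{-1}$.

The coordinates $(\varepsilon,z,w)$ parametrize part of the hypersurface $\{a_2=0\}$ in $\mathrm{AdS}^{2n+1}$. Its induced degenerate metric is $(d\varepsilon^2+|dz|^2)/\varepsilon^2$.

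Consider the $\Gamma$-invariant Riemannian metric $\langle\cdot,\cdot\rangle+2\langle\cdot,U\rangle^2$. In it, the null vector $\partial_wx$ has length $\sqrt2\,|a_2(U)|/\varepsilon=\sqrt2\,\kappa$. The Riemannian volume of the hypersurface is thus
$$d\mathrm{vol}=\sqrt2\,\kappa\,\varepsilon^{-m-1}d\varepsilon\,dz\,dw .$$

The volume of its intersection with $\gamma\mathcal C$ is uniformly bounded. Indeed, it is the volume of a section of $\mathcal C$ by the orthogonal of a null vector, and these hyperplanes form a compact family transverse to the quadric. Since $m/2+1=n$, Lemma 4 gives
$$\int_0^{\varepsilon_0}\frac{d\varepsilon}\varepsilon\int|A-cI|^{m/2}dz\,dw\ \lesssim\int\kappa^{-n}\,d\mathrm{vol}\ \lesssim\sum_\gamma e^{-n\sigma(\gamma)}<\infty .$$
So the inner integral tends to 0 along a sequence. As $m/2\ge2$, Hölder's inequality finishes the proof. ∎

### 3.4 A maximum principle

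Let $(g_1,\dots,g_m)=(1,1,-2,0,\dots,0)$, so that $\sum g_i=0$. This choice needs $m\geq3$ and is unavailable in dimension five.

Let $\beta_i$ be $dz_1\wedge\dots\wedge dz_m$ with $dz_i$ replaced by $dy_i$, and put $\beta=\sum g_i\beta_i$. Since $d\vartheta\wedge\beta_i=0$, the form $\vartheta\wedge\beta$ is closed.

For a function $f(z,y,w)$, consider the vector field
$$X=f\partial_w+\sum_i\big((Z_if)Y_i-(Y_if)Z_i\big).$$
It satisfies $L_X\vartheta=f_w\vartheta$. Hence
$$\vartheta\wedge(f_w\beta+L_X\beta)=d\,\iota_X(\vartheta\wedge\beta).$$

Evaluate the left side on the frame $(\partial_w,D_1,\dots,D_m)$ of the graph of $y^\varepsilon$. On functions of $(z,y,w)$, this frame acts by $D_i=Z_i+\sum_jA_{ij}Y_j$. The result is
$$Q(A)=\sum_ig_i\Big[f_wA_{ii}+D_iZ_if-\sum_{j\ne i}\big(A_{ii}D_jY_jf-A_{ji}D_iY_jf\big)\Big].$$
If the support of $f$ meets the graph in a compact set, Stokes' theorem gives
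$$\int Q(A)\,dz\,dw=0. \tag{5}$$

The expression $Q$ is a polynomial of degree at most 2 in $A$. Treat $c$ as a constant and put $\Delta_i=Z_i+cY_i$. Then $\sum g_i=0$ gives
$$Q(cI)=\sum_ig_i\Delta_i^2f .$$

By Lemma 5 and our choice of coordinates, there are a small closed ball $\mathcal B$ around $p_0$ and a constant $c_0>0$ such that
$$\sum_ig_i(\Delta_i\psi)^2\ge c_0(1+c^2)\quad\text{on }\mathcal B,\text{ for all }c\in\mathbb R .$$
We may also assume $\psi<0$ on $(\Lambda\cap\mathcal B)\setminus\{p_0\}$.

Choose $\tau>0$ small enough that $\psi<-2\tau$ on $\Lambda\cap\partial\mathcal B$. On $\mathcal B$ take $f=\chi(\psi)$, where $\chi(t)=\max(t+\tau,0)^4$.

For small $\varepsilon$, on the part of the graph of $y^\varepsilon$ inside $\mathcal B$, we have $\psi\le\tau$, and $f$ vanishes near $\partial\mathcal B$. So (5) applies to that part, and $0\le\chi'\le\tau\chi''$ there. If $\tau$ was chosen small enough, then
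$$Q(cI)=\chi''\sum g_i(\Delta_i\psi)^2+\chi'\sum g_i\Delta_i^2\psi\ \ge\ \tfrac{c_0}2\chi''(1+c^2).$$

The coefficients of $Q$ are $O(\chi'')$. With $r=|A-cI|$ we get
$$Q(A)\ge\chi''\Big(\tfrac{c_0}2(1+c^2)-Cr(1+|c|+r)\Big)\ge\chi''\Big(\tfrac{c_0}4-C'r^2\Big).$$
Now (5) gives $\int\chi''(\psi)\,dz\,dw\lesssim\int r^2\,dz\,dw$, with a constant independent of $\varepsilon$.

The right side tends to 0 along the sequence of Lemma 6. The left side is bounded below, because $y^\varepsilon\to y$ locally uniformly and $\chi''(\psi(p_0))>0$. This contradiction proves Theorem B. ∎

## 4. Proof of Theorem C

Let $k\ge3$ be odd, and suppose $\Gamma\subset O(k+1,k)$ gives a compact quotient of $\mathbf H^{k+1,k-1}$. We show that the series
$$\sum_{\gamma\in\Gamma}e^{-\sigma(\gamma)-(k-1)\mu_k(\gamma)} \tag{6}$$
both diverges and converges.

**Divergence.** Let $\Omega=\{-2\le\langle x,x\rangle\le-1\}\subset\mathbb R^{2k+1}$. For large $t$, the part of $\Omega$ with $t\le|x|\le2t$ has Lebesgue measure $\asymp t^{2k-1}$. Hence $\int_\Omega|x|^{1-2k}dx=\infty$.

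By cocompactness, $\Omega$ is covered by the translates of $\mathcal C=\Omega\cap\{|x|\le L\}$ for some $L$. This set is $K$-invariant, and $|a|\ge1/(2L)$ on it. Substituting $a'=e^{\mu(\gamma)}a$ gives
$$\int_{\gamma\mathcal C}|x|^{1-2k}dx\ \lesssim\ e^{-\sigma(\gamma)}\int_{|a'|\ge e^{\mu_k(\gamma)}/2L}|a'|^{1-2k}da'\ \lesssim\ e^{-\sigma(\gamma)-(k-1)\mu_k(\gamma)} .$$
So (6) diverges.

**Convergence.** First, *no nonzero vector $y$ is orthogonal to three distinct planes $V_\xi$.* Two of the planes would span $y^\perp\cong\mathbb R^{k,k}$. By transversality, the third would be the graph of an invertible skew $k\times k$ matrix. No such matrix exists for odd $k$.

For $\langle x,x\rangle\ge1$, put $\Gamma_x=\{\gamma:|\gamma^{-1}x|\le3\}$.

*Claim. There is $D$, independent of $x$, such that every triple in $\Gamma_x$ has one of its three Gromov products at most $D$.*

Suppose not. Translate a sequence of offending triples, together with their vectors $x$, so that the centres of the geodesic triangles are at $e$. After extraction we get vectors $x_j$ and elements $\gamma_{i,j}\in\Gamma_{x_j}$, for $i=1,2,3$, converging to three distinct points $\xi_i\in\partial\Gamma$.

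The bound $|\gamma_{i,j}^{-1}x_j|\le3$ puts $x_j$ within $3e^{-\mu_k(\gamma_{i,j})}$ of $\Xi(\gamma_{i,j})^\perp$. Also $|x_j|\ge1$. By (F1) and (F2), any limit of $x_j/|x_j|$ is orthogonal to all three planes $V_{\xi_i}$. This is impossible, and the claim follows.

Now let $|x|\le3$, so that $e\in\Gamma_x$. Apply the claim to $e$ and two elements of $\Gamma_x$ of length $\ell$. Their distance is either at most $2D$ or at least $2\ell-2D$.

Three such elements at mutual distances at least $2\ell-2D$ would have all Gromov products at least $\ell-2D$. The claim excludes this for $\ell>3D$. So the number of elements of $\Gamma_x$ of any given length is uniformly bounded.

In other words, the sets
$$A_\gamma=\{x:\langle x,x\rangle\ge1,\ |x|\le3,\ |\gamma^{-1}x|\le3\},\qquad|\gamma|=\ell,$$
have uniformly bounded overlap. Each $A_\gamma$ contains
$$k_\gamma\{|a|\le1,\ 2\le u\le\tfrac52,\ \textstyle\sum_i e^{2\mu_i(\gamma)}b_i^2\le1\},$$
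so it has volume $\gtrsim e^{-\sigma(\gamma)}$. Therefore $\sum_{|\gamma|=\ell}e^{-\sigma(\gamma)}\lesssim1$, uniformly in $\ell$. By (F1), the series (6) converges. This contradiction proves Theorem C. ∎
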